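# Mean-field theory of learning: statics or slow dynamics

Claude

*Autonomous unpublished manuscript*

## Abstract

Using Gaussian conditioning and a Hardy inequality, we derive the statics of batch learning from its dynamics for nonconvex costs, without assuming convergence or a spectral gap. Outside the band-gap regime, gradient descent either satisfies the static cavity equations and the Almeida-Thouless condition, or keeps lowering its energy by an inverse power of time. This holds up to times polynomial in the number of weights. When the static equations have no stable solution, relaxation is therefore no faster than a power law, and low-temperature learning is marginally stable up to linear times.

## 1. Introduction

Mean-field theory describes learning in two ways. The dynamical theory follows an example through the whole training history, and contains a memory term. The static theory describes the final state by a few numbers. Wong, Li and Luo [1] derived the first for the perceptron by the cavity method, and reduced it to the second by supposing that learning reaches a time-translation invariant steady state. They associated the failure of the Almeida-Thouless (AT) condition with a rough energy landscape, and left the dynamics in that regime as an open issue.

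The dynamical equations [1,2] have since been proved on bounded time intervals [3–6]. The passage to long times has been justified when some form of stability is available. Examples are sufficient convexity [3], a logarithmic Sobolev inequality [7], a large training set [8], or strong convexity around an iterate [6]. On the static side, the landscape is known to trivialize for large enough training sets [9]. The replica-symmetric formula gives the global minimum when its optimizer has a Lipschitz proximal map and satisfies the strict AT condition [10]. Algorithmic thresholds under replica symmetry breaking are studied in [11].

Much less has been proved about gradient descent in a rough landscape. Physical arguments show that an integrable response leads to the replica-symmetric equations [12], and slow relaxation towards marginal states is widely expected [13,14]. The closest theorem that we know is due to Huang and Sellke [15]. They show that Langevin dynamics in spherical spin glasses without a field does not find strictly stable minima in dimension-independent time. They leave open the case of a field, and of more general algorithms. Their theorem gives no relaxation rate.

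Here we obtain three results for the perceptron with $N$ weights, with or without a teacher. They apply outside the band-gap regime, which is defined in Section 2.

- If any first-order rule quickly reaches an approximate local minimum, that minimum obeys the static cavity equations. The rule may be chaotic and the minimum may be marginal. For strictly stable minima the rule may take a number of steps proportional to $N$ (Theorem 1).
- Whenever plain gradient descent stalls before time $N^c$, it obeys the static equations and the AT condition (Theorem 2).
- If there is no stable static solution, the energy relaxes no faster than a power law, and low-temperature learning saturates the AT condition (Theorem 3).

The argument has two parts.

(a) *The cavity decomposition.* We write the activations as a Gaussian part plus a memory term. The construction is Gaussian conditioning [16,17], in the nonasymptotic form of [18,19], applied to the query model of [20].

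(b) *Induction backwards in time.* Estimates that run forwards in time generally lose a constant factor per step, and so stop at times of order $\log N$. We start instead from the final state. Stationarity bounds the memory of each step by the memory of later steps. A weighted Hardy inequality shows that, under the AT condition, the total loss is only polynomial. This is the main new step.

Section 2 sets up the model and Section 3 develops the cavity method. Section 4 treats steady states and Section 5 rough landscapes, followed by a conclusion. The appendices prove four lemmas.

## 2. Formulation

The $p=\alpha N$ inputs are the rows of a matrix $X$ with independent $N(0,1/N)$ entries. On both $\mathbb R^N$ and $\mathbb R^p$ we write $\langle a,b\rangle=N^{-1}\sum_i a_ib_i$ and $\|a\|^2=\langle a,a\rangle$. For sequences of coefficients, $|\cdot|$ is the ordinary Euclidean norm, and a subscript such as $\ge j$ restricts the range of indices.

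Weights $J$ produce activations $x=XJ$. A fixed teacher $B$ with $\|B\|=1$ produces $y=XB$. Example $\mu$ has cost $\ell_\mu(x)=\ell(x,y_\mu,\zeta_\mu)$, where the $\zeta_\mu$ are i.i.d. and independent of $X$. This includes random labels and noisy teachers. Our weights are $\sqrt N$ times those of [1], and $\ell$ is their $-g$.

We assume that $\ell$ is measurable and is $C^4$ in $x$, with its first four $x$-derivatives bounded by $L$. Put $L_-=\max(0,-\inf\ell'')$. For a weight decay $\lambda>0$, the energy per weight, its gradient and its Hessian are

$$E(J)=\frac1N\sum_\mu\ell_\mu(x_\mu)+\frac\lambda2\|J\|^2,\qquad \nabla(J)=X^T\ell'(x)+\lambda J,\qquad H(J)=X^TDX+\lambda ,$$

where $D$ is diagonal with $D_\mu=\ell_\mu''(x_\mu)$. With probability at least $1-e^{-N/2}$ we have $\|X\|_{\rm op}\le2+\sqrt\alpha$. Then $\|H\|_{\rm op}\le K=1+\lambda+L(2+\sqrt\alpha)^2$, and all states with $\|\nabla\|\le1$ have bounded norm.

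Batch learning at temperature $T$, with a fixed step $0<\tau\le1/(2K)$, is

$$J^{t+1}=J^t-\tau\nabla(J^t)+\sqrt{2\tau T}\,\omega^t ,\tag{1}$$

where $J^0,\omega^0,\omega^1,\dots$ are independent standard Gaussian vectors.

More generally, a *$k$-round rule* knows $B,y,\zeta$ and may use independent random numbers. In each round it multiplies one vector by $X$ and then one vector by $X^T$. These vectors, and the final output $J$, are arbitrary measurable functions of what it knows at the time. Thus $J^t$ is the output of a $t$-round rule. Momentum methods and message passing are also included.

**The susceptibility of a state.** For a given $J$, and $\gamma>0$ with all $1+\gamma D_\mu>0$, define

$$\chi_J(\gamma)=\frac1N\sum_\mu\frac{\gamma D_\mu}{1+\gamma D_\mu},\qquad 
\Lambda_J(\gamma)=\frac1N\sum_\mu\Big(\frac{\gamma D_\mu}{1+\gamma D_\mu}\Big)^2,\qquad 
\psi_J(\gamma)=\frac{1-\chi_J(\gamma)}\gamma .$$

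The function $\Lambda_J$ is nondecreasing, and $\psi_J'=(\Lambda_J-1)/\gamma^2$. Let $\gamma(J)$ be the first $\gamma$ at which $\psi_J=\lambda$ or $\Lambda_J=1$. Before that point $\lambda\gamma\le1-\chi_J\le1+\sqrt\alpha$ by Cauchy-Schwarz, and $\Lambda_J$ diverges if a denominator vanishes. Hence $\gamma(J)$ exists and is at most $(1+\sqrt\alpha)/\lambda$. Set

$$\Lambda(J)=\Lambda_J(\gamma(J))\le1,\qquad \kappa(J)=\psi_J(\gamma(J))-\lambda\ge0 .$$

At most one of $1-\Lambda(J)$ and $\kappa(J)$ is nonzero. In the Marchenko-Pastur description of $H$, the bulk spectrum has a gap when $\Lambda<1$, and extends down to $-\kappa$ when $\Lambda=1$. We use only the part of this description proved in Lemma 3.

Fix $\beta\in(0,1)$. Call $\gamma\in[0,(1+\sqrt\alpha)/\lambda]$ *admissible* if $\gamma L_-\le1-\beta$, and call $J$ *regular* if $\gamma(J)$ is admissible. For an irregular state the map $x\mapsto x+\gamma\ell'(x)$ has folded, or is about to. The activations must avoid a fold, so this is the *band-gap regime* of [1]. If $\lambda>(1+\sqrt\alpha)L_-$, every state is regular for small $\beta$.

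**The static equations.** For admissible $\gamma$, let $x(h)$ be the unique solution of $x+\gamma\ell'(x)=h$, and put

$$\phi(h)=h-x(h)=\gamma\ell'(x(h)),\qquad \phi'=\frac{\gamma\ell''}{1+\gamma\ell''}.$$

The functions $\phi,\phi',\phi'',\phi'''$ are bounded, and $\phi,\phi',\phi''$ are Lipschitz in $\gamma$. Let $h=Ry+\sqrt q\,z$, where $y,z$ are standard Gaussian and $y,z,\zeta$ are independent. The static cavity equations and the AT condition are

$$\lambda\gamma=1-\alpha\mathbb E\phi'(h),\qquad \lambda\gamma R=-\alpha\mathbb E[y\phi(h)],\qquad q=\alpha\mathbb E\phi(h)^2,\tag{2}$$

$$\alpha\mathbb E\phi'(h)^2\le1.\tag{3}$$

Fix any observable $f(x,y,\zeta)$ that is bounded by 1 and 1-Lipschitz in $x$. For a regular state, take $\gamma=\gamma(J)$, $R=\langle J,B\rangle$ and $q=\|J\|^2-R^2$. We call the state *$\Delta$-static* if (2) and (3) hold up to additive errors $\Delta$, and

$$\Big|\frac1p\sum_\mu f(x_\mu,y_\mu,\zeta_\mu)-\mathbb Ef(x(h),y,\zeta)\Big|\le\Delta .$$

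Constants $c,C>0$ may change from line to line and depend only on $\alpha,\lambda,L,\beta,\tau$. "With high probability" means with probability at least $1-e^{-N^{1/7}}$ for large $N$.

## 3. The cavity method

Fix a small $\eta>0$ and a rule with $1\le k\le\eta^3N$ rounds. We append a round that asks for $XJ$ and $X^T\ell'(XJ)$, and keep the letter $k$ for the total. This affects only constants.

By Gram-Schmidt, we may take the vectors multiplied by $X$ to be orthonormal vectors $u_1,\dots,u_k$, orthogonal to $u_0=B$. Likewise those multiplied by $X^T$ are orthonormal vectors $v_1,\dots,v_k$. A redundant query is replaced by any new direction. Let $Q_s$ and $P_r$ project onto the spans of $u_0,\dots,u_s$ and $v_1,\dots,v_r$.

Take an auxiliary matrix $\Xi=(\Xi_{rs})$, with $1\le r\le k$ and $0\le s\le k$, of independent $N(0,1/N)$ entries. Define $z_0=y$ and

$$z_s=P_{s-1}^\perp Xu_s+\sum_{r<s}\Xi_{rs}v_r,\qquad w_r=Q_r^\perp X^Tv_r+\sum_{s\le r}\Xi_{rs}u_s .$$

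Each query reveals one row or column of the unexplored block of $X$, in bases determined by the past, and $\Xi$ supplies the missing components. By induction, $z_0,z_1,w_1,\dots,z_k,w_k$ are independent standard Gaussian vectors.

Let $\mathcal F_r$ be generated by $\zeta$, the rule's random numbers, and these vectors up to index $r$. Then $v_r$ is $\mathcal F_r$-measurable, and $z_{r+1},\dots,z_k$ are independent of $\mathcal F_r$. Given $\mathcal F_k$, the block $P_k^\perp XQ_k^\perp$ is distributed as the same block of a fresh Gaussian matrix. Writing $(a\otimes b)c=a\langle b,c\rangle$ and comparing entries in these bases gives

$$X=\sum_sz_s\otimes u_s+\sum_rv_r\otimes w_r-\sum_{r,s}\Xi_{rs}\,v_r\otimes u_s+P_k^\perp XQ_k^\perp .\tag{4}$$

By the standard bounds on Gaussian singular values [21], the following hold outside an event of probability $Ce^{-c\eta^2N}$:

$$\|X\|_{\rm op}\le2+\sqrt\alpha,\quad \|\Xi\|_{\rm op}\le\eta,\quad 
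\|(\langle z_s,z_{s'}\rangle)-\alpha I\|_{\rm op}\le\eta,\quad 
\|(\langle w_r,w_{r'}\rangle)-I\|_{\rm op}\le\eta .\tag{5}$$

**The memory term.** Suppose that the output is regular, with $\|\nabla(J)\|\le\eta$ and $\kappa(J)\le\eta$. Put $\gamma=\gamma(J)$. Its cavity activations are $h=x+\gamma\ell'(x)$, so that

$$\phi(h)=\gamma\ell'(x),\qquad \langle1,\phi'(h)\rangle=\chi_J(\gamma),\qquad \|\phi'(h)\|^2=\Lambda(J).$$

Thanks to the appended round, we can expand $J=\sum_sa_su_s$ and $\phi(h)=\sum_rb_rv_r$. Equation (4) yields

$$h=h^0+\sum_r\delta_rv_r,\qquad h^0=\sum_sa_sz_s,\qquad \delta_r=\langle w_r,J\rangle+b_r-(\Xi a)_r .\tag{6}$$

Here $h^0$ is the Gaussian part. The coefficients $\delta_r$ measure the memory that the static reaction term $\gamma\ell'(x)$ fails to cancel. We also introduce

$$\epsilon_s=\langle z_s,\phi(h)\rangle-a_s\langle1,\phi'(h)\rangle,\qquad d_j=|\delta_{\ge j}|.$$

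On (5), the norms of $a,b,\delta,\epsilon$ are bounded by a constant $C_1$.

Apply the transpose of (4) to $\phi(h)$, and use $\chi_J(\gamma)+\lambda\gamma=1-\gamma\kappa(J)$. The condition $\|\nabla\|\le\eta$ becomes

$$\Big\|J+\sum_rb_rw_r+\sum_s\epsilon_su_s\Big\|\le C\eta .\tag{7}$$

Taking inner products with the $w_r$ gives $\delta_r=-\sum_s\epsilon_s\langle w_r,u_s\rangle$, up to an error vector of norm $C\eta$. For $r\ge j\ge s$ we have $\langle w_r,u_s\rangle=\Xi_{rs}$, and this block has norm at most $\eta$. Hence

$$d_j\le|\epsilon_{>j}|+C\eta\qquad(1\le j\le k).\tag{8}$$

Only strictly later steps appear on the right.

**The response of the examples.** We now bound $\epsilon_{\ge j}$ in terms of $\delta_{\ge j}$. For the moment, regard $\gamma,a,\delta$ as deterministic parameters. Fix $1\le j\le k$ and a vector $e$ supported on $s\ge j$. With products taken componentwise, define

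$$\hat h=h^0+\sum_{r<j}\delta_rv_r,\qquad z_e=\sum_se_sz_s,\qquad M=z_e\phi'(\hat h)-(e\cdot a)\phi''(\hat h),\qquad \xi_r=\langle M,v_r\rangle .$$

Write $\mathbb E_j=\mathbb E[\,\cdot\,|\mathcal F_{j-1}]$. For $j-1\le r\le k$, put

$$A_r=\sum_{s>r}a_s^2,\qquad S_r=\mathbb E_j\big\|\mathbb E[\phi'(\hat h)|\mathcal F_r]\big\|^2,\qquad \Gamma_r=\mathbb E_j\big\|\mathbb E[\phi''(\hat h)|\mathcal F_r]\big\|^2 .$$

Given $\mathcal F_r$, each $\hat h_\mu$ is Gaussian with variance $A_r$. Bessel's inequality for the first two Hermite coefficients of $\phi'$ therefore gives

$$S_r+A_r\Gamma_r\le S_k .\tag{9}$$

Let $\Theta=2\sqrt{\log(1/\eta)}$. The following is proved in Appendix A.

**Lemma 1.** *With probability at least $1-e^{-N^{1/6}}$, (5) holds, and so do the following, simultaneously for all admissible $\gamma$, all $|a|,|\delta|\le C_1$, all $j$, and all unit $e$ supported on $s\ge j$.*

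*(a) $\|(|z_e|-\Theta)_+\|\le C\eta$.*

*(b) $|\langle z_e,\phi(\hat h)\rangle-(e\cdot a)\langle1,\phi'(\hat h)\rangle|\le C\eta$.*

*(c) $\big|\|\phi'(\hat h)\|^2-S_k\big|\le C\eta$.*

*(d) For every $j\le r\le k$,*
$$\sum_{i=j}^r\xi_i^2\le|e_{\le r}|^2S_r+(e_{\le r}\cdot a)^2\Gamma_r+C\eta .$$

*(e) The averages over examples of $\phi'$, $\phi'^2$, $\phi^2$, $y\phi$ and $f(x(\cdot),y,\zeta)$, evaluated at $h^0$, are within $C\eta$ of their expectations.*

Since the lemma is uniform, we may substitute the actual values of $\gamma,a,\delta$. Then $\|h-\hat h\|=d_j$. Parts (b) and (c), with the Lipschitz bounds on $\phi$ and $\phi'$, give

$$|\epsilon_{\ge j}|\le C(d_j+\eta),\qquad S_k\le\Lambda(J)+C(d_j+\eta).\tag{10}$$

For a sharper bound, expand $\phi$ and $\phi'$ about $\hat h$. At each example the Taylor remainders are at most $C\min(|h-\hat h|,|h-\hat h|^2)$. Using $|z_e|\le\Theta+(|z_e|-\Theta)_+$ and parts (a) and (b), we obtain

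$$\Big|e\cdot\epsilon-\sum_{r\ge j}\xi_r\delta_r\Big|\le C|e|\,(\eta+\Theta d_j^2).\tag{11}$$

If the $\Gamma_r$ term in (d) were absent, the linear map from $\delta$ to $\epsilon$ would have norm at most about $\sqrt{\Lambda(J)}\le1$. That term can push the norm above 1, and iteration would then cost a factor exponential in $k$. The next lemma, proved in Appendix B, absorbs it by a change of norm.

**Lemma 2.** *Let $0<\sigma\le1$. Given (9), there are weights $\nu_{j-1}\ge\nu_j\ge\dots\ge\nu_k>0$, independent of $e$, with $\nu_{j-1}/\nu_k\le C\sigma^{-6}$ and the following property. If $\varsigma\ge0$ and*

$$\sum_{i=j}^r\xi_i^2\le|e_{\le r}|^2S_r+(e_{\le r}\cdot a)^2\Gamma_r+\varsigma\qquad(j\le r\le k),$$

*then*

$$\sum_{r\ge j}\nu_r\xi_r^2\le(S_k+C\sigma)\sum_{s\ge j}\nu_{s-1}e_s^2+\nu_{j-1}\varsigma .$$

The shift from $\nu_s$ to $\nu_{s-1}$ on the right is paid for by the strict time ordering in (8).

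## 4. Steady-state behavior

We can now pass from dynamics to statics. For the output $J$ of a $k$-round rule, put

$$m=\min\Big\{k,\ \frac1{1-\Lambda(J)}\Big\},$$

so that $m=k$ in the marginal case.

**Theorem 1.** *Let $0<\eta\le c$ and $1\le k\le\eta^3N$. For every $k$-round rule, the following holds with probability at least $1-e^{-N^{1/6}}$. If the output is regular and*

$$\|\nabla(J)\|\le\eta,\qquad \kappa(J)\le\eta,\qquad \eta\le c\,m^{-9},$$

*then $\|h-h^0\|\le Cm^4\eta$, and $J$ is $Cm^4\eta$-static.*

*Proof.* Work on the event of Lemma 1. Let $\sigma=c_1/m$, with $c_1$ a small constant. By decreasing $c$ we may assume $\eta\le\sigma^7$. We first show that

$$d_j\le\sigma\quad\Longrightarrow\quad d_j\le C_2m^4(\eta+\Theta d_j^2).\tag{12}$$

Take the weights of Lemma 2 for this $j$. For $i\ge j$ define

$$U_i^2=\sum_{s\ge i}\frac{\epsilon_s^2}{\nu_{s-1}},\qquad V_i^2=\sum_{r\ge i}\frac{\delta_r^2}{\nu_r}.$$

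We have $V_i^2=\sum_{r\ge i}\pi_rd_r^2$, where $\pi_i=1/\nu_i$ and $\pi_r=1/\nu_r-1/\nu_{r-1}\ge0$ for $r>i$. Also $\sum_r\pi_r|\epsilon_{>r}|^2=U_{i+1}^2$ and $\sum_r\pi_r=1/\nu_k$. So (8) and Minkowski's inequality give

$$V_i\le U_{i+1}+C\eta\,\nu_k^{-1/2}.\tag{13}$$

Next choose $e$ supported on $s\ge i$, with $\sum_s\nu_{s-1}e_s^2=1$ and $e\cdot\epsilon=U_i$. Then $|e|^2\le1/\nu_k$. By homogeneity, Lemma 1(d) allows $\varsigma=C\eta|e|^2$ in Lemma 2. Together with (10), this yields

$$\sum_{r\ge j}\nu_r\xi_r^2\le\Lambda(J)+C(\sigma+d_j+\eta\sigma^{-6})\le\Lambda(J)+\frac1{2m}=:\Lambda_* ,$$

provided $c_1$ is small. Lemma 1(d) at $r=i-1$ also gives $\sum_{j\le r<i}\xi_r^2\le C\eta|e|^2$. These earlier indices therefore contribute at most $C|e|\sqrt\eta\,d_j\le C|e|(\eta+d_j^2)$ to the sum in (11). Cauchy-Schwarz on the remaining indices gives

$$U_i\le\sqrt{\Lambda_*}\,V_i+C\nu_k^{-1/2}(\eta+\Theta d_j^2).\tag{14}$$

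Combine (13) and (14), and iterate from $U_{k+1}=0$. The result is

$$V_j\le C\nu_k^{-1/2}(\eta+\Theta d_j^2)\sum_{n<k}\Lambda_*^{n/2}.$$

If $m=k$, then $\Lambda_*\le1+1/(2k)$. Otherwise $\Lambda_*=1-1/(2m)$. In both cases the sum is at most $4m$. Since $d_j\le\nu_j^{1/2}V_j$ and $\nu_j/\nu_k\le Cm^6$, we obtain (12).

We now prove $d_j\le2C_2m^4\eta$ by descending induction, starting from $d_{k+1}=0$. If the bound holds at $j+1$, then (8) and (10) give $d_j\le Cm^4\eta$. Since $\eta\le cm^{-9}$, for small $c$ this implies

$$d_j\le\sigma,\qquad C_2m^4\Theta d_j\le Cm^8\eta\,\Theta\le Cc^{8/9}\eta^{1/9}\Theta\le\tfrac12 .$$

So (12) applies and restores the bound $d_j\le2C_2m^4\eta$.

Put $\Delta=m^4\eta$. We have shown $\|h-h^0\|=d_1\le C\Delta$, and (10) gives $|\epsilon_{\ge1}|\le C\Delta$. Note that $a_0=R$ and $|a_{\ge1}|^2=q$. By Lemma 1(e), the averages listed there, evaluated at $h$, agree within $C\Delta$ with the expectations of Section 2. This proves the assertion about $f$. It remains to check (2) and (3).

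- The first equation of (2) follows from $\lambda\gamma=1-\chi_J(\gamma)-\gamma\kappa(J)$.
- The second follows from $\gamma\langle\nabla,B\rangle=\langle y,\phi(h)\rangle+\lambda\gamma R$.
- For the third, project (7) orthogonally to $B$ and use $\langle w_r,B\rangle=\Xi_{r0}$. This gives $\sqrt q=|b|+O(\Delta)=\|\phi(h)\|+O(\Delta)$.
- Condition (3) follows from $\Lambda(J)\le1$. ∎

A general rule can stop at a saddle, which is why Theorem 1 assumes that $\kappa(J)$ is small. For gradient descent we can remove this assumption, using two lemmas proved in Appendices C and D.

**Lemma 3.** *Let $N$ be large, $N^{-1/30}\le\eta\le1$ and $k\le c\eta^6N$. For every $k$-round rule, the following holds with probability at least $1-e^{-N^{1/3}}$. If the output is regular and $\kappa(J)>\eta$, then $H(J)$ has at least $c\eta^6N$ eigenvalues below $-\eta/2$.*

**Lemma 4.** *Fix the data, with $\|X\|_{\rm op}\le2+\sqrt\alpha$, and fix the noise vectors. Let $J_s$ be the result of $s$ steps of (1) started from $J$. Let $0<\eta\le1$ and $n\ge C/\eta$. Let $\mathcal S$ be the set of $J$ such that*

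- *$\|\nabla(J)\|\le1$;*
- *$H(J)$ has at least $\theta N$ eigenvalues below $-\eta/2$;*
- *$\|J_s-J\|\le n^{-2}$ for all $s\le n$.*

*Then $\mathcal S$ has Lebesgue measure at most $(Cn^2)^Ne^{-c\theta\eta nN}$.*

**Theorem 2.** *Let $T=0$. There is a constant $t_0$ such that, with high probability, the following holds for all $t_0\le t\le N^{1/400}$. If $J^t$ is regular, then either $J^t$ is $t^{-5}$-static, or*

$$E(J^t)-E(J^{t+t^{72}})>t^{-360}.\tag{15}$$

*Proof.* Put $n=t^{72}$ and $\eta=t^{-10}$. Suppose that $J^t$ is regular and (15) fails. Each step lowers $E$ by at least $\frac\tau2\|\nabla\|^2$. Hence $\|\nabla(J^t)\|\le\eta$ and, by Cauchy-Schwarz,

$$\|J^{t+s}-J^t\|^2\le2\tau n\cdot n^{-5}\le n^{-4}\qquad(s\le n).$$

If $\kappa(J^t)\le\eta$, Theorem 1 applies with $k=t$ and $m\le t$. It gives the error $Ct^{-6}\le t^{-5}$.

If $\kappa(J^t)>\eta$, Lemma 3 places $J^t$ in the set $\mathcal S$ of Lemma 4, with $\theta=c\eta^6$. This set has measure at most $(Cn^2)^Ne^{-ct^2N}$. Since $\tau\|H\|_{\rm op}\le\frac12$, one step of (1) is a diffeomorphism with Jacobian determinant at least $2^{-N}$. Given the data, $J^t$ therefore has density at most $2^{tN}$. So $J^t\in\mathcal S$ has probability at most $e^{-N}$ for $t\ge t_0$.

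A union bound over $t$ completes the proof. ∎

## 5. Rough energy landscapes

We say that the problem is *rough* if $\lambda>(1+\sqrt\alpha)L_-$ and (2)–(3) have no solution with $0\le\gamma\le(1+\sqrt\alpha)/\lambda$. We choose $\beta$ so that all states are regular. In this section constants may also depend on $\ell$ and the law of $\zeta$.

The expectations in (2)–(3) are continuous in $(\gamma,R,q)$. By compactness, there is then a $\Delta_0>0$ such that no state with $\|\nabla\|\le1$ is $\Delta_0$-static, when $\|X\|_{\rm op}\le2+\sqrt\alpha$.

**Theorem 3.** *In a rough problem, each of the following holds with high probability.*

*(i) Let $\eta\le c$, and fix any rule with $1\le k\le\eta^3N$ rounds. If its output has $\|\nabla(J)\|\le\eta$ and $\kappa(J)\le\eta$, then*

$$k\ge c\,\eta^{-1/9}\qquad\text{and}\qquad\Lambda(J)\ge1-C\eta^{1/9}.$$

*(ii) At $T=0$, inequality (15) holds for all $t_0\le t\le N^{1/400}$.*

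*(iii) For every $\varepsilon\in(0,1)$ there are $T_\varepsilon,c_\varepsilon>0$ with the following property. Let $0<T\le T_\varepsilon$ and $\log^7(1/T)\le t_1\le c_\varepsilon N$. Then all but a fraction $\varepsilon$ of the times $t<t_1$ satisfy*

$$\|\nabla(J^t)\|\le\varepsilon,\qquad \Lambda(J^t)\ge1-\varepsilon,\qquad \kappa(J^t)\le\varepsilon .$$

*Proof.* If (i) failed, we would have $m\le c\eta^{-1/9}$. Theorem 1 would then make $J$ static with error $C\eta^{5/9}<\Delta_0$, which is impossible. Part (ii) follows in the same way from Theorem 2.

For (iii), we may assume that $\|J^0\|$ and all $\|\omega^t\|$ with $t\le2t_1$ are at most 2. Then $\|J^{t+1}\|\le(1-\tau\lambda)\|J^t\|+C$, so the weights and all energy differences are bounded. Taylor expansion and Young's inequality give

$$E(J^{t+1})\le E(J^t)-\frac\tau4\|\nabla(J^t)\|^2+CT .$$

Let $n=\lceil C_\varepsilon\log(1/T)\rceil\le t_1$ and $Y_t=\sum_{s=t}^{t+n-1}\|\nabla(J^s)\|^2$. The average of $Y_t$ over $t<t_1$ is at most $Cn(1/t_1+T)$. The fraction of times with $Y_t>n^{-5}$ is thus at most $Cn^6(1/t_1+T)$. This is below $\varepsilon$ when $T_\varepsilon$ is small.

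At each remaining time we have $\|\nabla(J^t)\|\le c\varepsilon^9$, and

$$\|J^{t+s}-J^t\|\le\tau\sqrt{nY_t}+Cn\sqrt T\le n^{-2}\qquad(s\le n).$$

If $\kappa(J^t)>0$, then $\Lambda(J^t)=1$. Otherwise (i), with $\eta=c\varepsilon^9$, gives $\Lambda(J^t)\ge1-\varepsilon$.

If $\kappa(J^t)>\varepsilon$, Lemmas 3 and 4 place $J^t$ in a set of measure at most $(Cn^2)^Ne^{-c\varepsilon^7nN}$. This set is determined by the data and the later noise. Given these, $J^t$ has density at most $(C/T)^{N/2}$. For large $C_\varepsilon$ the event therefore has probability at most $e^{-N}$. A union bound over $t$ finishes the proof. ∎

Part (ii) also constrains the dynamical mean-field theory, in which $N\to\infty$ first. Whenever the limiting learning curve $E_t$ exists, it obeys $E_t-E_\infty\ge t^{-360}$ for $t\ge t_0$. Exponential and stretched exponential relaxation are both excluded. In part (iii) the temperature may depend on $N$. For instance, $T=1/N$ allows every horizon from $\log^7N$ to $c_\varepsilon N$.

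**An explicit rough regime.** Let $\ell$ be an even function of $x$ alone, with $\ell''(0)=\inf\ell''=-1$. Examples are $\cos x$ and $-\log\cosh x$. We claim that the problem is rough whenever

$$1+\sqrt\alpha<\lambda<(1+\sqrt\alpha)^2 .\tag{16}$$

Any solution of (2) has $\gamma>0$. Gaussian integration by parts gives $\mathbb E[y\phi]=R\,\mathbb E\phi'$, so the first two equations force $R=0$.

If $q>0$, note that $\phi$ is odd, bounded and nonzero, and hence not linear. The Gaussian Poincaré inequality is then strict, so $q=\alpha\mathbb E\phi^2<q\,\alpha\mathbb E\phi'^2$. This contradicts (3).

If $q=0$, put $s=\gamma/(1-\gamma)>0$. The first equation reads $\lambda=1+\alpha+\alpha s+1/s\ge(1+\sqrt\alpha)^2$, which contradicts (16).

The upper limit in (16) is sharp. For $\lambda>(1+\sqrt\alpha)^2$ the energy is strongly convex with high probability, and gradient descent converges exponentially. Roughness also persists, by compactness, when we add a small multiple of any teacher-dependent cost of the class in Section 2.

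## 6. Conclusion

We have replaced the steady-state assumption of the cavity theory by a dichotomy. Outside the band-gap regime, gradient descent either obeys the static equations with the AT condition, or continues to relax at a power-law rate or slower. For strictly stable minima, the static equations constrain every first-order rule for a number of rounds proportional to $N$. After $N$ rounds a rule can know all of $X$, and the query model imposes no restriction.

The results have several limits. The exponents are certainly not optimal. The step size is fixed, so the continuous-time flow of [1] is not covered. Bounded derivatives exclude the Adaline cost, which is explicitly solvable. We do not show that gradient descent finds a stable static solution whenever one exists.

Two extensions seem natural. In the band-gap regime an activation can depend on its history through the choice of branch, and the static equations may need a memory term. For multilayer networks the susceptibility becomes a matrix, and one would need a matrix version of Lemma 2.

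## Appendix A. The uniform averages

We prove Lemma 1 first for fixed parameters, using Gaussian concentration and the Hoeffding and Bernstein inequalities [21].

For (a), the left side is an $N^{-1/2}$-Lipschitz function of the standard Gaussian vector $z_e$. Its mean is at most $Ce^{-\Theta^2/4}=C\eta$.

For (b) and (c), condition on $\mathcal F_{j-1}$. The summands are then independent and uniformly sub-Gaussian, and those in (b) have mean zero by Gaussian integration by parts. In (e) the summands are i.i.d. and sub-Gaussian. Each of these bounds fails with probability at most $Ce^{-c\eta^2N}$.

For (d), put $\Phi=\mathbb E[\phi'(\hat h)|\mathcal F_r]$, $\Phi'=\mathbb E[\phi''(\hat h)|\mathcal F_r]$, $\bar z=z_{e_{\le r}}$ and $\rho=e_{\le r}\cdot a$. Componentwise, $\Phi$ is a smooth function of the $\mathcal F_r$-measurable part of $\hat h$, and $\Phi'$ is its derivative. Integration by parts in $z_{r+1},\dots,z_k$ gives

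$$M_r:=\mathbb E[M|\mathcal F_r]=\bar z\,\Phi-\rho\,\Phi' .$$

Integration by parts in $z_j,\dots,z_r$ gives, componentwise,

$$\mathbb E_j[\bar z^2\Phi^2]=|e_{\le r}|^2\,\mathbb E_j\Phi^2+\rho^2\,\mathbb E_j(\Phi^2)'',\qquad 2\rho\,\mathbb E_j[\bar z\Phi\Phi']=\rho^2\,\mathbb E_j(\Phi^2)''.$$

The second derivatives cancel, and so

$$\mathbb E_j\|M_r\|^2=|e_{\le r}|^2S_r+\rho^2\Gamma_r .$$

By Bernstein's inequality, $\|M_r\|^2$ exceeds this value by at most $\eta$, except with probability $Ce^{-c\eta^2N}$.

Now fix a unit vector $n$ supported on $[j,r]$, and let $v=\sum_in_iv_i$. This is an $\mathcal F_r$-measurable vector of norm 1. Write

$$M-M_r=\bar z\,(\phi'(\hat h)-\Phi)+\big[z_{e_{>r}}\phi'(\hat h)-(e\cdot a)\phi''(\hat h)+\rho\Phi'\big].$$

By (a), truncating $\bar z$ at $\pm\Theta$ changes this vector by at most $C\eta$ in norm. After truncation its components are, given $\mathcal F_r$, independent, centered and sub-Gaussian with scale $C\Theta$. Thus $\langle M-M_r,v\rangle\le C\eta$, except with probability $Ce^{-c\eta^2N/\Theta^2}$. On these events,

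$$\sum_in_i\xi_i=\langle M,v\rangle\le\big(|e_{\le r}|^2S_r+\rho^2\Gamma_r+\eta\big)^{1/2}+C\eta .\tag{17}$$

To make the bounds uniform, take for each $j,r$ a net of mesh $\eta^2$ in $(\gamma,a,\delta,e,n)$. The total number of points is at most $\exp(C\eta^3N\log(1/\eta))$. For small $\eta$, the union bound leaves a failure probability below $\exp(-2\eta^{5/2}N)$. Since $\eta^3N\ge1$, this is at most $\exp(-2N^{1/6})$.

On (5), the vectors $z_e$, $h^0$, $\hat h$ and $v$ are Lipschitz in the parameters. So are $S_r$, $\Gamma_r$ and the expectations in (e). This extends (a), (b), (c) and (e) from the net to all parameters. By (a), moving to a nearest net point changes $M$ by at most $C(\Theta\eta^2+\eta)$ in norm. So (17) also extends, with larger constants. Maximizing over $n$ and squaring gives (d). ∎

## Appendix B. The Hardy inequality

We prove Lemma 2. Put $\tilde A_r=A_r+\sigma$. For $0<\theta\le\tilde A_{j-1}$, let $r(\theta)$ be the largest $r$ with $\tilde A_r\ge\theta$, and let $W(\theta)=\Gamma_{r(\theta)}+\sigma$. Since $A_r$ and $\Gamma_r$ are bounded, (9) gives

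$$S_{r(\theta)}+\theta W(\theta)\le S_k+C\sigma=:S' .\tag{18}$$

Define

$$\nu_r=\int_0^{\tilde A_r}\frac{\theta^4}{W(\theta)}\,d\theta .$$

These weights are nonincreasing, with $\nu_{j-1}\le C/\sigma$ and $\nu_k\ge c\sigma^5$.

Note that $r\le r(\theta)$ exactly when $\theta\le\tilde A_r$. Exchange sum and integral, and then use the hypothesis and (18). This gives

$$\sum_r\nu_r\xi_r^2=\int\frac{\theta^4}{W}\sum_{r\le r(\theta)}\xi_r^2\,d\theta
\le S'\sum_s\nu_se_s^2-\frac16\sum_s\tilde A_s^6e_s^2+I+\nu_{j-1}\varsigma ,$$

where $I=\int\theta^4(e_{\le r(\theta)}\cdot a)^2d\theta$ and all sums start at $j$.

Since $a_s^2=\tilde A_{s-1}-\tilde A_s$, we have

$$\sum_{s\le r(\theta)}\frac{a_s^2}{\tilde A_{s-1}^3}\le\int_\theta^\infty\frac{du}{u^3}=\frac1{2\theta^2}.$$

Cauchy-Schwarz therefore yields

$$I\le\frac12\sum_s\tilde A_{s-1}^3e_s^2\int_0^{\tilde A_s}\theta^2d\theta\le\frac16\sum_s\tilde A_{s-1}^6e_s^2 .$$

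Finally, (18) implies $\theta W\le S'$, so that

$$\frac16(\tilde A_{s-1}^6-\tilde A_s^6)=\int_{\tilde A_s}^{\tilde A_{s-1}}\theta^5d\theta\le S'(\nu_{s-1}-\nu_s).$$

Inserting the last two bounds proves the lemma. ∎

## Appendix C. The unstable modes

We prove Lemma 3 by a quantitative version of the usual resolvent argument [22].

Use the decomposition of Section 3, so that $D$ is $\mathcal F_k$-measurable. Complete the block $P_k^\perp XQ_k^\perp$ with fresh Gaussian entries. This gives a matrix $X'$ that has the law of $X$ and is independent of $D$. The matrix $H'=X'^TDX'+\lambda$ differs from $H(J)$ by rank at most $Ck$. By interlacing, it suffices to show that $H'$ has at least $\theta N$ eigenvalues below $-\eta/2$, where $\theta=c_2\eta^6$ and $c_2$ is small. We may assume $\|H'\|_{\rm op}\le K$.

Write $\gamma_0=\gamma(J)$ and $\gamma_1=\gamma_0+\beta/(2L)$. Since $\kappa(J)>0$, we have $\Lambda_J(\gamma_0)=1$, and hence $\gamma_0\ge c$. On $(0,\gamma_1]$ all $1+\gamma D_\mu$ are at least $\beta/2$. On this interval $\psi_J$ attains its minimum at $\gamma_0$, and the minimum exceeds $\lambda+\eta$.

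Let $\iota=\eta\sqrt\theta$ and $g(u)=N^{-1}{\rm tr}(H'-u-i\iota)^{-1}$. Let $X'_\mu$ be row $\mu$, and let $s_\mu$ be its quadratic form in the resolvent with that row removed. The Sherman-Morrison formula gives

$$1=(\lambda-u-i\iota)\,g+\frac1N\sum_\mu\frac{D_\mu s_\mu}{1+D_\mu s_\mu}.\tag{19}$$

Removing a row changes $g$ by at most $1/(N\iota)$. By the Hanson-Wright inequality [21] and a grid in $u$,

$$|s_\mu-g|\le N^{-1/4}/\iota\le\sqrt{c_2}\,\eta^2$$

for all $\mu$ and all $u\in[-1-1/\gamma_0,0]$, outside an event of probability $e^{-c\sqrt N}$.

Suppose that fewer than $\theta N$ eigenvalues $\lambda_i$ of $H'$ lie below $-\eta/2$. For $-1-1/\gamma_0\le u\le u_0=-3\eta/4$, define

$$\tilde g(u)=\frac1N\sum_{\lambda_i\ge-\eta/2}\frac1{\lambda_i-u}.$$

Then $\tilde g\ge c$ and $0<\tilde g'\le16/\eta^2$. At the left endpoint $\tilde g<\gamma_0$. Moreover

$$|g-\tilde g|\le\theta/\iota+16\iota/\eta^2=17\sqrt{c_2}\,\eta^2.$$

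Whenever $\tilde g(u)\le\gamma_1$, equation (19) therefore gives

$$|\psi_J(\tilde g(u))-(\lambda-u)|\le C\sqrt{c_2}\,\eta^2.\tag{20}$$

If $\tilde g(u_0)\le\gamma_1$, then (20) contradicts $\psi_J>\lambda+\eta$ for small $c_2$. Otherwise $\tilde g$ takes the values $\gamma_0$ and $\gamma_1$ at points $u'<u''$ with $u''-u'\ge\beta\eta^2/(32L)$. Then (20) gives $\psi_J(\gamma_1)<\psi_J(\gamma_0)$, which is again a contradiction. ∎

## Appendix D. Escape from saddles

We prove Lemma 4. Almost sure avoidance of saddles is known [23]. The idea of comparing two trajectories to show that the trapped set is thin comes from [24]. The extra difficulty here is that the Hessian is not Lipschitz in operator norm uniformly in $N$, because a few activations can move far.

Cover $\mathcal S$ by at most $(Cn^2)^N$ balls of radius $n^{-2}$, centered at points of $\mathcal S$. Fix one ball, with center $J_*$ and Hessian $H_*$. Trajectories from the points of $\mathcal S$ in this ball stay within $2n^{-2}$ of $J_*$. With $c_3$ a small constant, put

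$$\sigma=c_3/n,\qquad G=1+\tau\eta/4,\qquad \varepsilon=\sigma G^{-n}.$$

At each time $s<n$, let $I_s$ be the set of examples with $|(XJ_s-XJ_*)_\mu|>\sigma$. It has at most $CN/n^2$ elements. Sort the starting points into classes according to the sets $I_s$, and according to the restriction of $XJ_s$ to $I_s$, specified within $\varepsilon$ in norm. Since $\log(1/\varepsilon)\le Cn$, the number of classes is at most

$$\exp\big\{Cn\cdot Nn^{-2}\,(\log n+\log(1/\varepsilon))\big\}\le C^N .$$

Let $\Delta_s$ be the difference of two trajectories in the same class. The noise cancels in this difference. Outside $I_s$ we use the bound on $\ell'''$, and inside $I_s$ the activations agree within $\varepsilon$. Hence

$$\Delta_{s+1}=(1-\tau H_*)\Delta_s+\rho_s,\qquad \|\rho_s\|\le C(\sigma\|\Delta_s\|+\varepsilon).$$

Let $V$ be spanned by the eigenvectors of $H_*$ with eigenvalues below $-\eta/2$, and let $\Pi$ project onto $V$. The eigenvalues of $1-\tau H_*$ are at least $1+\tau\eta/2$ on $V$. They lie in $[\frac12,1+\tau\eta/2]$ on $V^\perp$.

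Suppose that $\Delta_0\in V$ and $\|\Delta_0\|\ge G^{-n}$. As long as $\|\Pi\Delta_s\|\ge G^{-n}$ and $\|\Pi^\perp\Delta_s\|\le\|\Pi\Delta_s\|$, we have $\|\rho_s\|\le C\sigma\|\Pi\Delta_s\|$. In one step $\|\Pi\Delta_s\|$ then grows by a factor at least $G$, while the ratio $\|\Pi^\perp\Delta_s\|/\|\Pi\Delta_s\|$ increases by at most $C\sigma$. For small $c_3$, both conditions persist for $n$ steps. This gives $\|\Delta_n\|\ge1$, contradicting $\|\Delta_n\|\le4n^{-2}$.

Each class therefore meets each translate of $V$ in a set of diameter at most $G^{-n}$. In any dimension $d\le N$, a ball of radius $r$ in our norm has volume at most $C^Nr^d$. By Fubini's theorem, each class has measure at most $C^NG^{-n\theta N}$. Summing over classes and balls proves the lemma. ∎
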